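# Narrow Subtrees, Short Lists: Explicit List Tree Codes with Polynomial-Time Decoding

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tree codes protect a message that must be encoded while it is still being produced. Their list-decodable version, introduced by Braverman and Efremenko, tolerates a fraction $1-\varepsilon$ of errors with a constant alphabet and a constant average list size. Such codes were obtained by the probabilistic method, and to our knowledge no explicit construction is known. Explicit tree codes of constant distance have appeared very recently, but we show that distance, however close to one, does not bound the average list size. In this work we give a deterministic construction of list tree codes over a constant alphabet, with polynomial-time encoding and list decoding. Its average list size is at most $(1+\gamma)/\varepsilon$ for any fixed $\gamma>0$, whereas no code can go asymptotically below $1/\varepsilon-1$. The analysis parallels the $\ell_{0,\infty}$ viewpoint of convolutional sparse coding: we control only subtrees with few nodes on each level, and prove that this local guarantee bounds the entire list.

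**Index Terms.** Tree Codes, List Decoding, Explicit Constructions, Local Sparsity, Interactive Communication.

## I. Introduction

A central object in coding for interactive communication is the tree code of Schulman [2]. It emits one symbol for each input letter, and any two encodings must disagree in a constant fraction of the positions that follow the first difference of their inputs. Schulman proved that a constant alphabet suffices, but his proof was not constructive. Explicit constructions first needed a polynomial alphabet [3], and later a polylogarithmic or somewhat smaller one [4]–[6]. Constant alphabet and constant distance have now been achieved together by Dittmer and Ostrovsky [7] and, independently, by Wang [8], whose codes are linear and efficiently decodable.

Unique decoding breaks down once half of the symbols are corrupted. To pass this barrier, Braverman and Efremenko [9] introduced *list tree codes*. Here the receiver keeps, at every moment, all messages that agree with each suffix of the received word in more than an $\varepsilon$ fraction of the places. Over $n$ steps, these candidates must span a tree with only $O(n)$ nodes. They showed that a random code has this property, and used it to build interactive protocols for high noise rates. Efficient randomized protocols for this regime were given in [10].

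This leaves three questions:

1. Does large distance already force a constant average list size?
2. If not, can list tree codes over a constant alphabet be constructed explicitly?
3. Can their lists be computed in polynomial time?

For block codes the first question is settled affirmatively by the Johnson bound. For tree codes we will see that the answer is negative, so the distance guarantees of [7], [8] cannot by themselves resolve the second. We answer the second and third questions affirmatively, with a nearly optimal list size (Theorem 10).

Our analysis parallels an idea of Papyan, Sulam and Elad [1]. In convolutional sparse coding, they replaced the total number of non-zeros by the largest number in a local stripe, the $\ell_{0,\infty}$ norm, and obtained guarantees that do not degrade with the signal length. We do the same for a tree of candidates, with its levels as the stripes. Three devices from their proofs also have counterparts here: attention to the dominant coefficient, a Spark condition, and an exchange of the order of summation.

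Several other ingredients have earlier sources. Encoding the past at all dyadic scales goes back to [3], and combining codes that handle different lags to [4]. Shifting and adding input vectors was used in [6]. We claim no priority for such superpositions as a route to pairwise distance, where our construction may overlap with [7], [8]. A link between tree codes and compressed sensing was proposed in [11]. Our decoder counts its branches in the manner of [12], and the passage from local to global is a self-improvement argument in the spirit of [13].

Section II recalls list tree codes, and Section III describes a layered code over a large alphabet. Section IV introduces the local measure and shows why distance is inadequate. Section V contains the main analysis, Section VI reduces the alphabet to a constant, and Section VII concludes. The longer proofs are in the appendices.

## II. Tree Codes and Their Lists – Preliminaries

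Let $\Gamma$ be an input alphabet of size $d\ge2$. A *node at level $t$* is a string $x\in\Gamma^t$, and $x_{\le s}$ denotes its prefix of length $s$. A *code* $C$ of depth $n\le\infty$ assigns a label $C(x)\in\Sigma$ to each node at levels $1,\dots,n$. A message is transmitted by sending the labels of its prefixes. Throughout, intervals consist of integers.

The code has *distance* $\delta$ if, whenever $x,x'\in\Gamma^u$ first differ at position $s+1$, their prefixes have different labels on at least $\delta(u-s)$ of the levels in $(s,u]$.

Given $w\in\Sigma^n$, a node $x$ at level $u\le n$ is *$\varepsilon$-close* to $w$ if
$$
\#\{t\in(s,u]:\ C(x_{\le t})=w_t\}>\varepsilon(u-s) \tag{1}
$$
for all $0\le s<u$. We write $\mathcal L_u(w)$ for the set of these nodes.

**Definition 1** ([9]). The *prefix list* $\mathrm{PL}(w)$ consists of all non-empty prefixes of nodes in $\bigcup_{u\le n}\mathcal L_u(w)$. A code of depth $n$ is an *$(\varepsilon,L)$-list tree code* if $|\mathrm{PL}(w)|\le Ln$ for every $w$.

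The average list size $L$ cannot be much smaller than $1/\varepsilon$. Put $k=\lceil1/\varepsilon\rceil-1$, take $k$ messages that are distinct by level $k$, and let $w_t$ be the label of message number $t \bmod k$. Each message is $\varepsilon$-close to $w$ whenever its turn comes. Hence every code has a word $w$ with
$$
|\mathrm{PL}(w)|\ge k(n-2k). \tag{2}
$$

We use the following form of Sudan's algorithm [14]–[16]. Given $n_0$ distinct points of $\mathbb F^2$, whose first coordinates may repeat, and an integer $k\ge1$, one can list all polynomials of degree at most $k$ that pass through more than $\sqrt{2kn_0}$ of the points. The algorithm is deterministic and runs in time polynomial in $n_0$, $k$ and $|\mathbb F|$.

## III. The Layered Code

Fix a depth $n\ge2$ and an integer $K\ge2$. Put $m=\lfloor\log_2n\rfloor$ and choose a prime $Kn<p\le2Kn$. In this section an input symbol is a polynomial
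$$
x_v=\sum_{k=0}^m x_{v,k}z^k\in\mathbb F_p[z].
$$
We set $x_{v,k}=0$ if $v\le0$ or $k\notin[0,m]$, and $\deg0=-\infty$.

A *window* of scale $\ell\in[0,m]$ is a dyadic interval $J$. Its *stripe* $I(J)$ is an interval slightly in its past:
$$
J=[j2^\ell,(j+1)2^\ell),\qquad I(J)=[(j-3)2^\ell,(j-1)2^\ell).
$$
Let $J_\ell(t)$ be the window of scale $\ell$ that contains $t$, and let $I_\ell(t)$ be its stripe. Two geometric facts will be used repeatedly.

**(F1)** If $v\in I_\ell(t)$, then $2^\ell<t-v<4\cdot2^\ell$. Every position lies in exactly two stripes of each scale.

**(F2)** Every position $v\ge1$ to the left of $I_\ell(t)$ lies in $I_{\ell'}(t)$ for some $\ell'>\ell$. In particular, the stripes of $t$ cover $[1,t-2]$.

For (F2), note that the right end of $I_{\ell+1}(t)$ is $(\lfloor j/2\rfloor-1)2^{\ell+1}\ge(j-3)2^\ell$. Moreover, $I_m(t)$ has no positive position, and $I_0(t)=\{t-3,t-2\}$.

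The $k$-th layer of a stripe defines a polynomial of degree less than $2|J|$,
$$
g_{J,k}[x](Y)=\sum_{v\in I(J)}x_{v,k}\,Y^{v-\min I(J)}.
$$
Put $\alpha_\ell=\ell+1$, and $\beta_{t,i}=K(t-1)+i$ for $1\le t\le n$ and $1\le i\le K$. Each of these two families consists of distinct elements of $\mathbb F_p$.

**Definition 2.** The *layered code* labels a node $x$ at level $t$ by $x_t$, $x_{t-1}$ and the field elements
$$
y_{t,D,\kappa,i}=\sum_{\ell=0}^m\alpha_\ell^{\kappa}\;g_{J_\ell(t),\,D-\ell}[x](\beta_{t,i}), \tag{3}
$$
for $0\le D\le2m$, $0\le\kappa<K$ and $1\le i\le K$.

In words, each scale is encoded by a Reed–Solomon code, raised by $\ell$ layers, and added to all the others. The code is linear. A label has at most $(2K^2+2)(m+1)$ field elements, so it is only a constant factor longer than an input symbol. We record two algebraic facts.

**(F3)** Any $r\le K$ columns of the Vandermonde matrix $(\alpha_\ell^\kappa)$ are independent, already on the first $r$ rows.

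**(F4)** Say that $g$ *vanishes at level $t$* if $g(\beta_{t,i})=0$ for all $i$. A non-zero polynomial of degree less than $2|J|$ vanishes at fewer than $2|J|/K$ levels.

## IV. From Global Size to Local Width

### A. The $\ell_{0,\infty}$ Norm of a Subtree

A *subtree* $T$ with root $r$ is a finite set of extensions of $r$ that contains the whole route from $r$ to each of its nodes. The root may be any node. We write $T_t$ for the nodes of $T$ at level $t$, and $h(T)$ for the number of levels it occupies below $r$.

**Definition 3.** The *size* $\|T\|_0$ is the number of non-root nodes of $T$. Its *width* is $\|T\|_{0,\infty}=\max_t|T_t|$.

**Definition 4.** A level below the root is a *collision* of $T$ if two distinct nodes of $T$ on that level have the same label. A code is *$(W,\eta)$-separating* if every subtree with $\|T\|_{0,\infty}\le W$ has at most $\eta\,h(T)$ collisions.

Applied to two diverging paths, with $W\ge2$, this gives distance $1-\eta$. The definition asks for much more, because a narrow subtree can have arbitrarily many leaves: short branches may keep appearing and dying out.

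### B. Pairwise versus Local Bounds

Distance compares two paths at a time. It does not prevent many short branches from imitating one long branch, each for a little while.

**Theorem 5** (Distance does not bound the list size). *For every $\delta<1$ there is an alphabet $\Sigma$ with the following property. For infinitely many $n$, some binary-input code of depth $n$ over $\Sigma$ has distance $\delta$ and a word $w$ with $|\mathrm{PL}(w)|=\Omega(n\log n)$, for every $\varepsilon<1/5$.*

*Proof.* Start from a code of distance $(1+\delta)/2$ over a constant alphabet [2]. Let $M\ge2/(1-\delta)$ be a multiple of $4$, and let $n$ be a power of $M$.

For each $i\ge1$ and each interval $(jM^i,(j+1)M^i]\subseteq(0,n]$, form a branch. It leaves the trunk $0^n$ after level $jM^i+M^{i-1}$ and runs to the end of the interval. The departure levels are distinct, so the branches are disjoint. Give a new label $\star$ to the trunk at odd levels, and to each branch at the even levels in the second half of its interval. Let $w=\star^n$.

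Consider the route to the end of a branch. A suffix of length $a\le M^i$ has at least $a/4$ stars. A longer suffix has at least $M^i/4+\lfloor(a-M^i)/2\rfloor\ge a/5$. Thus all branches lie in $\mathrm{PL}(w)$, and their total size is at least $\frac34n\log_Mn$.

A path meets at most one branch. Two diverged paths gain a new coincidence only if they follow branches of different scales $i>i'$. They then gain at most $M^{i-1}/4$ coincidences, all at least $M^i/4$ levels after their divergence. The distance therefore drops by at most $1/M$, and remains at least $\delta$. ∎

## V. Theoretical Study

We first show that separation is the right local condition. We then establish it for the layered code, and finally decode that code. Table I collects the notation.

| Symbol | Meaning |
|---|---|
| $\varepsilon$ | required fraction of agreements |
| $\Vert T\Vert_0,\ \Vert T\Vert_{0,\infty},\ h(T)$ | size, width and height of a subtree |
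| $W,\ \eta$ | allowed width and fraction of collisions |
| $J,\ I(J)$ | a window and its stripe |
| $g_{J,k}$ | polynomial formed from layer $k$ of $I(J)$ |
| $K$ | redundancy parameter of the layered code |

*Table I: Notation.*

### A. From Narrow Subtrees to the Whole List

We rely on the standard long-path decomposition. The *span* of a downward path is the interval of levels it occupies.

**Lemma 1.** *The non-root nodes of a subtree can be partitioned into downward paths, each ending at a leaf, with the following property. If a node of $P$ has an ancestor in another path $Q$, then the span of $Q$ strictly contains that of $P$.*

*Proof.* Process the leaves from deepest to shallowest, assigning to each the unused part of its route. In the situation described, $Q$ was formed before $P$. It therefore ends at least as deep, and it starts strictly higher. ∎

**Theorem 6** (List size using the $\ell_{0,\infty}$ norm). *Let $\varepsilon,\gamma\in(0,1)$, and put*
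$$
W=2\big\lceil e^{16/(\varepsilon\gamma)}\big\rceil,\qquad \eta=\frac{\gamma}{3W}.
$$
*Every $(W,\eta)$-separating code of finite depth is an $(\varepsilon,(1+\gamma)/\varepsilon)$-list tree code.*

*Proof.* Fix $w$. Call a subtree *supported* if each of its leaves satisfies (1) for all $s$ from the level of the root onwards. The prefix list, together with the empty string, is supported.

Suppose first that $T$ is supported and has width at most $W$. Applying (1) to each path of Lemma 1, at least $\varepsilon\|T\|_0$ of its nodes agree with $w$. A level that is not a collision has at most one such node, and a collision has at most $W$. Hence
$$
\|T\|_0\le A\,h(T),\qquad A=\frac{1+W\eta}{\varepsilon}=\frac{1+\gamma/3}{\varepsilon}. \tag{4}
$$

Now let $R$ be the maximum of $\|T\|_0/h(T)$ over all supported subtrees of positive height. If there are none, the prefix list is empty. Otherwise let $T$ attain the maximum, and write $h=h(T)$.

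We select the paths of $T$ in rounds. Let $U_i$ be the union of the spans of the paths still unselected before round $i$, so that $U_1\supseteq U_2\supseteq\cdots$. In round $i$, consider the unselected paths whose spans are maximal under inclusion, and select a minimal subfamily of them that covers $U_i$. A minimal cover by intervals covers each level at most twice.

By Lemma 1, the ancestors of a selected path were selected in earlier rounds. Thus the root and the paths of the first $k$ rounds form a supported subtree $T^k$ of width at most $2k$. For $k\le W/2$, inequality (4) gives
$$
\sum_{i\le k}|U_i|\le\|T^k\|_0\le Ah.
$$
Put $H=\sum_{k\le W/2}1/k\ge16/(\varepsilon\gamma)$. The last inequality, taken at $k=W/2$, shows that some $k\le W/2$ satisfies $k|U_k|\le Ah/H$. Fix this $k$.

Let $(a,e]$ be a maximal interval of $U_{k+1}$. All nodes of $T$ at level $a$ belong to $T^k$, so there are at most $2k$ of them. Every unselected path with span in $(a,e]$ lies below one of these nodes. The routes from one such node to the leaves of these paths form a supported subtree of height at most $e-a$, and so of size at most $R(e-a)$. Summing over the nodes and the intervals,
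$$
Rh=\|T\|_0\le Ah+2kR\,|U_{k+1}|\le Ah+\frac{2A}{H}Rh.
$$
Since $2A/H\le\gamma/4$, we obtain $R\le A/(1-\gamma/4)\le(1+\gamma)/\varepsilon$. ∎

### B. Separation Guarantee for the Layered Code

**Theorem 7** (Separation of the layered code). *For every $W$, the layered code is $(W,\,42W^2/K)$-separating.*

The bound does not depend on the depth, although every label mixes about $\log n$ scales. The reason is that in the difference of two nodes, only the scales that reach the highest layer matter. If at most $K$ scales reach it, (F3) prevents them from cancelling. A double count shows that, in a narrow subtree, only $O(W^2)$ scales are dominant at an average level. The proof is in Appendix A.

### C. Recovery Guarantee for the Layered Code

For the reduction of the alphabet we need to decode when every level offers several possible labels.

**Theorem 8** (List recovery of the layered code). *Let $\xi\in(0,1)$, $q\ge1$ and $a_0=\lceil8/\xi\rceil$. For every sufficiently large constant $K$, depending only on $\xi$ and $q$, the following task can be solved deterministically in time polynomial in $n$.*

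*The input is a level $u\in(a_0,n]$, sets $S_1,\dots,S_u$ of at most $q$ labels each, and $a_0$ input symbols. The output is a list containing every node $x$ at level $u$ such that:*

- *$x$ ends with the given $a_0$ symbols; and*
- *for every $a\in(a_0,u]$, the label of $x_{\le t}$ lies in $S_t$ for at least $\xi a$ of the last $a$ levels $t$.*

The algorithm is greedy. It determines one layer of one stripe at a time, in an order that makes the interference from distant scales known in advance. The proof is in Appendix B.

## VI. Constant Alphabet and Unbounded Depth

The symbols of the layered code have $O(\log^2n)$ bits. We spread each of them over a block of that length, and leave short lags to a second, much shallower code.

**Theorem 9** (Reduction of the alphabet). *Fix $d,W\ge2$ and $\eta,\varepsilon\in(0,1)$. There is an alphabet $\Sigma_1$, and for each $n\ge2$ a depth $n'=O(\log^2n)$, such that the following holds.*

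*Any $(W,\eta/(6W))$-separating code $C'$ of depth $n'$, with inputs in $\Gamma$ and labels in $\Sigma'$, yields a $(W,\eta)$-separating code of depth $n$, with inputs in $\Gamma$ and labels in $\Sigma_1\times\Sigma'\times\Sigma'$. Its labels and lists $\mathcal L_u(w)$ can be computed deterministically, in time polynomial in $n$ and in the time needed for the same tasks for $C'$.*

The proof is in Appendix C. To end the recursion, mere existence is enough.

**Lemma 2.** *For all $d,W,\eta$ there is an alphabet $\Sigma_0$ over which $(W,\eta)$-separating codes of every finite depth exist.*

*Proof.* Choose the labels independently and uniformly. A subtree $T$ of width at most $W$ and height $h\ge1$ has more than $\eta h$ collisions with probability at most $2^h(W^2/|\Sigma_0|)^{\eta h}$, provided that $|\Sigma_0|\ge W^2$. Give this event the weight $\omega_T=2^{-(dW+3)h}$.

A given node is a non-root node of at most $h2^{dWh}$ such subtrees of height $h$. Their weights, summed over all heights, total at most $\sum_hh8^{-h}<1/4$. Therefore the product of $1-\omega_{T'}$, over the subtrees $T'$ that share a non-root node with $T$, is at least $(3/4)^{Wh}$.

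The Lovász Local Lemma [17] states that all the events can be avoided if the probability of each is at most $\omega_T$ times this product. This holds for a sufficiently large $\Sigma_0$. ∎

We can now state and prove the main result.

**Theorem 10** (Explicit list tree codes). *For every $d\ge2$ and $\varepsilon,\gamma\in(0,1)$ there are a finite alphabet $\Sigma$ and a code of infinite depth on the $d$-ary tree with the following properties.*

1. *The label of a node at level $t$ is computable deterministically in time polynomial in $t$.*
2. *The code has distance at least $1-\gamma$.*
3. *For every $n$ and every $w\in\Sigma^n$, we have $|\mathrm{PL}(w)|\le(1+\gamma)n/\varepsilon$.*
4. *The set $\mathrm{PL}(w)$ is computable deterministically in time polynomial in $n$.*

*Proof.* Take $W$ and $\eta$ from Theorem 6. We first construct, for every finite depth $n$, a $(W,\eta/3)$-separating code that can be list decoded from agreement $\varepsilon/2$.

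Three applications of Theorem 9 reduce this to a separating code of depth $n_3=O((\log\log\log n)^2)$, with constant parameters. A tree of that depth has $o(\log n)$ nodes, hence $n^{o(1)}$ labelings over $\Sigma_0$ and $n^{o(1)}$ subtrees. Exhaustive search finds the code promised by Lemma 2 and also decodes it. The resulting alphabet does not depend on $n$, and all running times are polynomial.

Let $C^j$ be this code for depth $2^j$. The *epoch* of a level $t$ is the least $j\ge1$ with $t\le2^j$. Label a node $x$ in epoch $j$ by the pair $(C^j(x),C^{j+1}(x))$. This gives property 1.

Let $T$ have width at most $W$, root at level $s$, and height $h$. Its collisions in epoch $j$ are collisions, under $C^j$, of $T$ cut at level $2^j$. They number at most $\frac\eta3\min(h,2^j-s)$. For the epochs before the last one, the numbers $2^j-s$ are less than $h$ and at least double each time. The total is therefore at most $\frac\eta3(h+2h)=\eta h$. So the code is $(W,\eta)$-separating. This gives property 2, and Theorem 6 gives property 3.

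For property 4, let $u$ lie in epoch $j\ge3$; smaller $u$ are handled by enumeration. Every level in $(2^{j-2},u]$ carries a label of $C^j$, and these are more than half of the first $u$ levels. Read the corresponding components of $w$, and fill the earlier levels arbitrarily. Every node of $\mathcal L_u(w)$ is $(\varepsilon/2)$-close to this word under $C^j$. We decode $C^j$ and test each candidate against (1). Doing this for all $u\le n$ yields $\mathrm{PL}(w)$. ∎

Taking $\gamma=\varepsilon$ gives average list size $1/\varepsilon+1$. By (2), this is asymptotically within an additive $2$ of the best that any code can achieve.

## VII. Conclusion and Future Work

We have constructed list tree codes explicitly, over a constant alphabet, with nearly optimal average list size and polynomial-time list decoding. Pairwise distance is too weak for this purpose, but a guarantee for subtrees of bounded $\ell_{0,\infty}$ norm is sufficient, and a layered code provides it at constant rate.

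The constants are poor. The width $W$ is exponential in $1/(\varepsilon\gamma)$, so the alphabet is very large, and the exponents in the running times depend on the parameters. Two natural next goals are a rate close to $\varepsilon$ and a decoder whose exponent is independent of $\varepsilon$. Neither is attained here.

## Appendix A: Separation Guarantee (Proof of Theorem 7)

Let $T$ have width at most $W$ and height $h$, and decompose it as in Lemma 1. For two distinct paths $P,Q$ whose spans meet, let $(a,e]$ be the intersection of the spans. Let $\Delta$ be the difference of their leaves, restricted to positions at most $e$. Counting by levels instead of by pairs,
$$
\sum_{\{P,Q\}}(e-a)=\sum_t\binom{|T_t|}{2}\le\frac{W^2h}{2}. \tag{5}
$$

For a window $J$ of scale $\ell\ge1$, put $\sigma(J)=\min J-|J|/2-1$. Note that $\sigma(J)=\max I(J)+|J|/2$. Call $J$ *active* for $\{P,Q\}$ if $a<\sigma(J)$, $\min J\le e$, and there is $k\ge0$ such that:

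- the largest degree of $\Delta_v$ for $v\in I(J)$ is $k$;
- $\deg\Delta_v<k$ for all $v<\min I(J)$;
- $\deg\Delta_v\le k+1$ for all $v\le\sigma(J)$.

The *leading polynomial* of this active window is $g_{J,k}[\Delta]$. It is non-zero, and is determined up to sign by $J$ and $\{P,Q\}$.

**Step 1: the active windows have small total length.** Fix $\{P,Q\}$. Every active window satisfies $e-a>|J|/2$.

Consider first the active windows with $\min I(J)\le a$. For these, $a\in[\min J-3|J|,\min J)$, which allows at most three windows per scale. The powers of two below $2(e-a)$ sum to less than $4(e-a)$. So these windows have total length at most $12(e-a)$.

The other active windows have $I(J)\subseteq(a,e]$. Let $\tau_k$ be the first position of $(a,e]$ at which $\Delta$ has degree at least $k$, with $\tau_k=e+1$ if there is none. If $J$ is active with degree $k$, then $\tau_k\in I(J)$ and $\tau_{k+2}>\sigma(J)$. Hence $|J|<2(\tau_{k+2}-\tau_k)$. By (F1), each $k$ allows at most two windows per scale. Since $\tau_k$ is non-decreasing and lies in $[a+1,e+1]$, these windows have total length at most
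$$
\sum_{k\ge0}8(\tau_{k+2}-\tau_k)\le16(e-a).
$$

Together with (5), the sum $\Lambda$ of $|J|$ over all pairs and all their active windows satisfies
$$
\Lambda\le28\cdot\frac{W^2h}{2}=14W^2h. \tag{6}
$$

**Step 2: dominant scales are active.** Let $x\ne x'$ in $T_t$ have the same label, and put $f=x-x'$. Then $f_t=f_{t-1}=0$, so by (F2) some stripe of $t$ contains a non-zero entry of $f$. Define
$$
D=\max_\ell\Big(\ell+\max_{v\in I_\ell(t)}\deg f_v\Big),
$$
and let $\mathcal M$ be the set of scales that attain the maximum.

Take $\ell\in\mathcal M$ with $\ell\ge1$, and put $J=J_\ell(t)$ and $k=D-\ell$. By (F2), a position to the left of $I(J)$ lies in a stripe of larger scale, so $f$ has degree less than $k$ there. A position $v\le\sigma(J)$ lies in $I_{\ell-1}(t)$ or to its left, so $\deg f_v\le k+1$.

The ancestors of $x$ and $x'$ at level $\sigma(J)$ are distinct, because they differ on $I(J)$. Let $P$ and $Q$ be the paths that contain them. By Lemma 1, both paths reach level $t$. The difference of their leaves equals $f$ up to position $\sigma(J)$. Thus $J$ is active for $\{P,Q\}$, with leading polynomial $\pm g_{J,k}[f]$.

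**Step 3: counting collisions.** By linearity and (3), equality of the two labels in layer $D$ gives
$$
\sum_{\ell\in\mathcal M}\alpha_\ell^\kappa\;g_{J_\ell(t),D-\ell}[f](\beta_{t,i})=0\qquad\text{for all }\kappa,i.
$$

If $|\mathcal M|>K$, then by Step 2 the level $t$ lies in at least $K$ active windows. At most $\Lambda/K$ levels have this property.

If $|\mathcal M|\le K$, then (F3) shows that each polynomial in the sum vanishes at level $t$. This is impossible at scale $0$, by (F4) and $K\ge2$. Hence the leading polynomial of some active window vanishes at level $t$. By (F4), at most $2\Lambda/K$ levels have this property.

In view of (6), the number of collisions is at most $3\Lambda/K\le42W^2h/K$. ∎

## Appendix B: Recovery Guarantee (Proof of Theorem 8)

We start with a Johnson-type count.

**Lemma 3.** *Let $Z_1,\dots,Z_M$, with $M\ge1$, be subsets of $Z$ of size at least $\mu>0$, with pairwise intersections of size at most $\nu$. If $2\nu|Z|\le\mu^2$, then*
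$$
M\le\frac{2|Z|}{\mu}\qquad\text{and}\qquad\sum_i\Big(|Z_i|-\frac\mu2\Big)\le|Z|-\frac\mu2 .
$$

*Proof.* If the first claim failed, take $M_0=\lfloor2|Z|/\mu\rfloor+1$ of the sets. Their union would have size at least $M_0\big(\mu-(M_0-1)\nu/2\big)\ge M_0\mu/2>|Z|$, which is impossible. Hence $M\nu\le\mu$, and so $\sum_i|Z_i|\le|Z|+\binom M2\nu\le|Z|+(M-1)\mu/2$. ∎

Put $c=\lceil\log_2(16/\xi)\rceil$ and $\theta=\xi/(8c)$, and assume that $K>\max(8c,\,4q^2/\theta^2)$. The *age* of a position $v\in[1,u]$ is $u-v+1$. Fix a node $x$ that must appear in the output, and call a level $t$ *good* if the label of $x_{\le t}$ lies in $S_t$.

**Step 1: choosing the windows.** For a window $J$, let $J^\circ$ be the set of levels in $J\cap[1,u]$ of age at least $2^{-c}|J|$. Call $J$ *near* if $I(J)$ contains a position of $[1,u]$ of age less than $2^c|J|$. There are at most $2^c+3$ near windows per scale, hence $O(\log n)$ in all.

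Let $v$ have age $a>a_0$. From the at least $\xi a$ good levels in $[v,u]$, discard those of age less than $\xi a/4$ and those with $t-v<\xi a/4$. At least $\xi a/2-1\ge\xi a/4$ levels remain.

Each remaining level has $t-v\ge2$. By (F1) and (F2), it lies in a window $J$ with $v\in I(J)$ and $2^{-c}a<|J|<a$. At most $2c$ windows satisfy these two conditions. One of them therefore contains at least $\xi a/(8c)\ge\theta|J|$ of the remaining levels. This window is near, and these levels lie in $J^\circ$.

It follows that some family $\mathcal J$ of near windows has two properties:

- **(a)** every position of age $a>a_0$ lies in $I(J)$ for some $J\in\mathcal J$ with $|J|>2^{-c}a$;
- **(b)** for every $J\in\mathcal J$, the set $J^\circ$ contains at least $\theta|J|$ good levels.

The algorithm tries all families of near windows that satisfy (a). There are $n^{O(1)}$ of them.

**Step 2: the order of decoding.** For a fixed $\mathcal J$, a *task* is a pair $(J,k)$ with $J\in\mathcal J$ and $0\le k\le m$. Its purpose is to determine $g_{J,k}$, that is, layer $k$ of $I(J)$. If $J$ has scale $\ell$, the task has priority $k+2\ell$. Tasks are performed in order of decreasing priority.

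Consider a task $(J,k)$ and a level $t\in J^\circ$, and look at (3) with $D=k+\ell$. The term of scale $\ell'$ involves the coefficients $x_{v,k'}$ with $v\in I_{\ell'}(t)$ and $k'=k+\ell-\ell'$. We claim that if $|\ell'-\ell|>4c$, all these coefficients have already been assigned.

This is clear if the coefficient is zero by convention, or if $v$ has age at most $a_0$. Otherwise, by (a), it is assigned by a task of priority $k'+2\ell''$, where $\ell''>\log_2\mathrm{age}(v)-c$. There are two cases.

- If $\ell'<\ell-4c$, then $\mathrm{age}(v)>\mathrm{age}(t)\ge2^{\ell-c}$. The priority exceeds $(k+4c)+2(\ell-2c)=k+2\ell$.
- If $\ell'>\ell+4c$, then $\mathrm{age}(v)>2^{\ell'}$ by (F1). The priority exceeds $k+\ell+\ell'-2c>k+2\ell$.

This proves the claim. After these terms are subtracted, at most $8c+1\le K$ scales remain. Solving the square Vandermonde system of (F3), each proposed label at level $t$ yields proposed values for $g_{J,k}(\beta_{t,i})$, $i=1,\dots,K$. These values are correct if the label and the earlier assignments are correct.

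**Step 3: branching.** A *state* consists of the coefficients assigned so far and, for each $J\in\mathcal J$, a set $Z_J$ of pairs $(t,\text{label})$. Initially only the given $a_0$ symbols are assigned, and $Z_J$ contains all pairs with $t\in J^\circ$ and label in $S_t$. We abandon $\mathcal J$ if some $|Z_J|<\theta|J|$.

In task $(J,k)$, a polynomial $g$ of degree less than $2|J|$ *matches* a pair if it takes all $K$ values proposed by that pair. For each $g$ that matches pairs on at least $\theta|J|$ distinct levels, we create a child state. In the child, $Z_J$ is replaced by the matched pairs, and layer $k$ of $I(J)$ is read from $g$.

Sudan's algorithm finds all such $g$. Indeed, there are at most $Kq|J|$ points, each such $g$ passes through at least $K\theta|J|$ of them, and $K\theta^2>4q$.

If (b) holds, then after every task some state has the true coefficients of $x$ and retains the true labels of all good levels in each $J^\circ$. By (a), this state ends with the whole of $x$.

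**Step 4: the number of states.** Give each state the potential
$$
\prod_{J\in\mathcal J}\big(|Z_J|-\theta|J|/2\big).
$$
By (F4), two distinct polynomials match at most $\nu=2q|J|/K$ common pairs. Since $|Z_J|\le q|J|$ and $K>4q^2/\theta^2$, Lemma 3 applies with $\mu=\theta|J|$. The potentials of the children therefore sum to at most the potential of the parent.

The initial potential is at most $\prod_Jq|J|$, and every state has potential at least $\prod_J\theta|J|/2$. So after each task there are at most $(2q/\theta)^{|\mathcal J|}=n^{O(1)}$ states. There are $O(\log^2n)$ tasks, and the total time is polynomial. ∎

## Appendix C: Reduction of the Alphabet (Proof of Theorem 9)

We need block codes obtained by standard concatenation [18].

**Lemma 4.** *Let $c_1\ge1$ be an integer, $\varepsilon\in(0,1)$ and $0<\eta_1\le\varepsilon^2/8$. There is an alphabet $\Sigma_1$ such that, for every $b$, some code $E:\{0,1\}^{c_1b}\to\Sigma_1^b$ has the following properties. Distinct codewords agree in at most $\eta_1b$ places. At most $4/\varepsilon$ codewords agree with a given word in $\varepsilon b/2$ places or more. Encoding, and listing these codewords, take deterministic time polynomial in $b$.*

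*Proof.* The list size follows from the agreement bound and Lemma 3. For bounded $b$, write the whole message in every letter.

For large $b$, put $\rho=\min(\eta_1/3,\,\varepsilon^3/2000)$, $k=\lceil\log_2b\rceil$, $b_1=\lfloor b/k\rfloor$ and $r=\lceil2c_1/\rho\rceil$. Regard the message as a polynomial of degree at most $\rho b_1$ over the field of size $2^{rk}$, and evaluate it at $b_1$ points. Encode each value by an inner code of length $k$ whose words agree pairwise in at most $\rho k$ places. Greedy search finds such a code in polynomial time when $|\Sigma_1|^\rho\ge2^{r+1}$. Pad the result to length $b$. Two codewords then agree in at most $2\rho b+k\le\eta_1b$ places.

A codeword with $\varepsilon b/2$ agreements has at least $\varepsilon k/4$ agreements in at least $\varepsilon b_1/8$ of the inner blocks. By Lemma 3, each block admits at most $8/\varepsilon$ such inner words, and these are found by enumeration. Sudan's algorithm then recovers the message, because $\varepsilon^3>1024\rho$. ∎

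**Construction.** Apply Theorem 8 with $\xi=\varepsilon/4$ and $q=\lfloor4/\varepsilon\rfloor$. Choose $K$ large enough for that theorem, and also at least $\max(d,\,252W^2/\eta)$. Take the layered code of depth $n$, and put
$$
b=(m+1)\lfloor\log_dp\rfloor,\qquad\lambda=(a_0+2)b,\qquad n'=2\lambda.
$$
A block of $b$ input letters is represented injectively by one input symbol of the layered code. A label of the layered code has at most $c_1b$ bits, where $c_1$ depends only on $K$ and $d$. Take $E$ from Lemma 4 with $\eta_1=\min(\eta/(3W^2),\,\varepsilon^2/8)$.

Block $i$ is the interval $((i-1)b,ib]$. Let $X_i$ be the symbol that represents the input on block $i$. During block $i+1$, the first component of the new code transmits, letter by letter, the $E$-encoding of the layered label of $X_{\le i}$.

Frame $f\ge0$ is the interval $(f\lambda,(f+2)\lambda]$. We run $C'$ afresh on each frame, placing even frames in the second component and odd frames in the third. Unused entries receive a fixed letter.

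**Separation.** Let $T$ have width at most $W$, root at level $s$, and height $h$. Suppose that $x\ne x'$ in $T_t$ have the same label, and let $v$ be their first difference.

If $t-v<\lambda$, then $v$ and $t$ lie in a common frame $f$. The two nodes have a common ancestor at level $\max(s,f\lambda)$, and $t$ is a collision under $C'$ of the part of $T$ below that ancestor within the frame. Each frame has at most $W$ such parts, and each level lies in at most two frames. These collisions therefore number at most
$$
2W\cdot\frac{\eta}{6W}\,h=\frac{\eta h}{3}.
$$

If $t-v\ge\lambda$, then $h\ge b$. The nodes of $T$ at levels divisible by $b$, together with their ancestor at level $b\lfloor s/b\rfloor$, form a subtree $\hat T$ for the layered code. It has width at most $W$ and height $\hat h\le h/b+1\le2h/b$. If $t$ lies in block $i+1$, then $x$ and $x'$ have distinct ancestors at level $i$ of $\hat T$.

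When $i$ is a collision of $\hat T$, block $i+1$ contributes at most $b$ collisions of this second kind. Otherwise it contributes at most $\binom W2\eta_1b$. By Theorem 7, the total is at most
$$
\Big(\frac{42W^2}{K}+\frac{W^2\eta_1}{2}\Big)b\hat h\le\Big(\frac{84W^2}{K}+W^2\eta_1\Big)h\le\frac{2\eta h}{3}.
$$
Adding the two cases, the code is $(W,\eta)$-separating.

**Decoding.** Let $x\in\mathcal L_u(w)$. Agreement of a label implies agreement of each of its components. If $u\le\lambda$, decoding $C'$ on frame $0$ lists $x$.

Otherwise choose $f$ with $(f+1)\lambda<u\le(f+2)\lambda$. Decoding $C'$ on this frame gives a list that contains the restriction of $x$ to $(f\lambda,u]$, and so covers its last $\lambda$ letters. Put $\hat u=\lfloor u/b\rfloor-1$, which exceeds $a_0$. The last $\lambda$ letters determine the last $a_0$ symbols of $X_{\le\hat u}$, as well as all the letters after them.

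For $i\le\hat u$, let $S_i$ consist of the labels whose $E$-encodings agree with the first component of $w$ in at least $\varepsilon b/2$ places of block $i+1$. Lemma 4 computes these sets and gives $|S_i|\le q$.

Let $a_0<a\le\hat u$. The last $a$ labels of $X_{\le\hat u}$ occupy $a$ full blocks, followed by fewer than $b$ further levels. By (1), this suffix has more than $\varepsilon ab$ agreements. The blocks whose true label is not in $S_i$ contribute at most $\varepsilon ab/2$ of them. Hence at least $\varepsilon a/2-1\ge\xi a$ of these $a$ labels lie in their sets.

Running the algorithm of Theorem 8 for each candidate from frame $f$ therefore produces a list that contains $x$. Testing all the resulting nodes against (1) yields exactly $\mathcal L_u(w)$, within the stated time. ∎
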